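# Self-Repelling Motions in the Plane: There and Back Again

Claude

*Autonomous unpublished manuscript*

**Abstract.** The true self-avoiding walk and the self-repelling Brownian polymer are pushed away from the places where they have spent time. In the plane they are predicted to outrun simple random walk, which is itself only barely recurrent. We prove that they are recurrent nonetheless. For almost every initial profile under the stationary measure, and at every strength of repulsion, the continuous-time walk spends an infinite time at each site of $\mathbb Z^2$, and the polymer does the same in each nonempty open subset of $\mathbb R^2$. Both are transient in higher dimensions, so Pólya's dichotomy survives self-repulsion.

The proof enlarges the process with its occupation flow and applies Itô's formula in both directions of time. The occupation derivative cancels, and a finite-dimensional Poisson equation remains. The argument is quantitative: under strict repulsion, the expected planar range at time $T$ lies between constant multiples of $T/\sqrt{\log T}$ and $T/\log\log T$.

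## 1 Introduction

Our starting point is a formula of Kesten, Spitzer and Whitman [19, Section 4]. If $(X_n)$ is a walk on $\mathbb Z^d$ with stationary increments, then

$$\lim_{n\to\infty}\frac1n\,\mathbb E\,\#\{X_0,\dots,X_{n-1}\}=\mathbb P(X_k\ne X_0\ \text{for all }k\ge1).\tag{1}$$

To see this, count each site at its last visit before time $n$. By stationarity, the expected count is $\sum_{l<n}\mathbb P(X_k\neq X_0,\ 1\le k\le l)$, and the summands decrease to the right side of (1). For planar simple random walk both sides vanish, but only just, since the range has order $n/\log n$. Can a planar walker make them positive by avoiding its own past?

The standard model of such a walker is the *true self-avoiding walk* of Amit, Parisi and Peliti [1]. In its continuous-time form [8, 24], it jumps from $x$ to a neighbor $y$ at rate

$$w\big(V_t(x)-V_t(y)\big),\qquad V_t(x)=V_0(x)+\mathcal O_t(\{x\}),\qquad \mathcal O_t=\int_0^t\delta_{X_s}\,ds.\tag{2}$$

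Here $V_0$ is an initial profile, and a typical rate function is $w(u)=e^{\beta u}$. Its counterpart in $\mathbb R^d$ is the *self-repelling Brownian polymer* [5, 14],

$$dX_t=-\nabla V_t(X_t)\,dt+dW_t,\qquad V_t=V_0+b*\mathcal O_t,\tag{3}$$

where $b$ is a smooth positive definite kernel. To our knowledge, recurrence in the plane has not been decided for either model, from the stationary profile or from the empty one.

Much more is known about the displacement. In dimension one, several lattice versions scale like $t^{2/3}$ [10, 22, 24, 25]. Tarrès, Tóth and Valkó [20] and Horváth, Tóth and Vető [8] found a law for $V_0$ under which the profile seen from the particle is stationary, and the higher-dimensional theory has been developed in that regime. For $d\ge3$ the motion is diffusive [8]. For the planar polymer, Tóth and Valkó [23] proved that

$$t\log\log t\lesssim \mathbb E|X_t|^2\lesssim t\log t$$

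in the sense of Laplace transforms, and they predicted the order $t\sqrt{\log t}$. Cannizzaro and Giles [3] obtained an invariance principle under weak coupling that supports this prediction.

Superdiffusivity makes the question delicate. The recurrence criterion of Conze [4] and Schmidt [16] for stationary planar walks requires control of the walk on the scale $\sqrt t$, which is not available here. Self-repulsion can also destroy recurrence. By a theorem of Nguyen [13], the walk with bond repulsion is transient on a spherically symmetric tree with about $n^{3/4}$ vertices at level $n$, although simple random walk on that tree is recurrent.

We use the viewpoint of Tissot-Daguette [21]. There, a process is lifted to the *occupied process* $(\mathcal O,X)$. Itô's formula keeps its classical shape, with the time derivative replaced by an *occupation derivative* $\partial_{\mathfrak o}$, and the space variable stays finite-dimensional. For (2) and (3), the operator $\partial_{\mathfrak o}$ also changes sign when time is reversed, as a time derivative should. It can therefore be eliminated.

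### 1.1 Contributions

Our main result is Theorem 4.2. It states that for $d\le2$ and almost every stationary profile $V_0$,

$$\mathcal O_\infty(A)=\infty\quad\text{for every nonempty open set }A,\qquad\text{almost surely}.\tag{4}$$

On the lattice, $A$ may be a single site. No smallness condition is imposed on the interaction, and the stationary measure of the walk need not be Gaussian.

The proof bounds how often the particle travels from far away to the origin. Take a cutoff $\varphi$ that equals one near the origin and zero beyond distance $R$. We write the drift of $\varphi(X_t)$, away from the origin, as the divergence of a vector field that depends on the current profile. Theorem 3.1 turns such a divergence into the sum of a forward and a backward martingale. In the plane, Proposition 2 bounds their quadratic variation per unit time by

$$C\int|\nabla\varphi(x)|^2\log(2+|x|)\,dx.\tag{5}$$

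Self-repulsion thus costs at most one logarithm over the usual Dirichlet energy. Since $\int^\infty dr/(r\log r)=\infty$, the quantity (5) can still be made arbitrarily small.

Several ingredients come from earlier work. The symmetry under time reversal is the Yaglom reversibility of [8, 20], of which we prove the pathwise form that we need. The use of the Brascamp–Lieb inequality for the walk follows [8]. Forward–backward martingales go back to Lyons and Zheng [12]; see [7, 18] for nonreversible versions. Correcting a test function by a vector field is the idea behind the Dirichlet principle of Gaudillière and Landim [6], which we discuss in Section 3.2.1.

### 1.2 Applications

The estimates also measure how recurrent the motion is. For the planar walk with $w(u)=e^{\beta u}$, Theorems 4.1 and 5.1 give

$$\frac{T}{C\sqrt{\log T}}\le\mathbb E\,\#\{X_t:t\le T\}\le\frac{CT}{\log\log T}.\tag{6}$$

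The time spent at the origin lies between the orders $\log\log T$ and $\sqrt{\log T}$, in probability. It is therefore much smaller than for simple random walk, where the order is $\log T$. Theorem 5.2 adds transience for $d\ge3$ and completes the analogue of Pólya's theorem.

Like the results of [3, 8, 20, 23], ours concern the stationary regime. They do not cover the empty profile $V_0=0$ or the discrete-time walk.

## 2 Self-Repelling Occupied Processes

We treat both models together. Let $\mathbb X$ be $\mathbb Z^d$ for the walk and $\mathbb R^d$ for the polymer. Let $\lambda$ be counting or Lebesgue measure, and write $\int f\,dx=\int f\,d\lambda$. The closed ball of $\mathbb X$ with center $0$ and radius $r$ is $B_r$. On the lattice,

$$\nabla_if(x)=f(x+e_i)-f(x),\qquad \operatorname{div}J(x)=\sum_{i=1}^d\big(J_i(x)-J_i(x-e_i)\big),\qquad\Delta=\operatorname{div}\nabla.$$

A *test function* is a function with compact support, which is required to be smooth if $\mathbb X=\mathbb R^d$. We set $\hat f(p)=\int e^{-ip\cdot x}f(x)\,dx$, where $p$ ranges over $[-\pi,\pi]^d$ or $\mathbb R^d$. For a test function $f$, let $\Delta^{-1}f$ be its convolution with the standard fundamental solution of $\Delta$. If $d\ge3$ or $\int f\,dx=0$, Plancherel's identity gives

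$$\int|\nabla\Delta^{-1}f|^2\,dx\le C\int\frac{|\hat f(p)|^2}{|p|^2}\,dp<\infty.\tag{7}$$

The letter $\mathfrak o$ denotes a finite measure with compact support, and $\langle f,\mathfrak o\rangle=\int f\,d\mathfrak o$. Constants $C$ may depend on the model and on a fixed radius $r$, but on nothing else.

### 2.1 True Self-Avoiding Walk

Let $w:\mathbb R\to(0,\infty)$ be continuous, and set $\Phi(u)=\int_0^u(w(v)-w(-v))\,dv$. We assume that $\Phi$ is $\mathcal C^2$, convex and not identically zero, and that

$$\inf_u\big(w(u)+w(-u)\big)>0,\qquad w+\Phi''\le Ce^{\kappa\Phi}\quad\text{for some }\kappa\in(0,\tfrac12).\tag{8}$$

**Example 1.** The rate $w(u)=e^{\beta u}$ qualifies for every $\beta>0$. The walker then selects the neighbor $y$ with probability proportional to $e^{-\beta V_t(y)}$, which is the rule of [1]. Every positive, nondecreasing, nonconstant $w\in\mathcal C^1$ with $w$ and $w'$ bounded qualifies as well, and so do the rates considered in [8].

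Let $\Omega$ be the space of real functions on $\mathbb Z^d$ modulo additive constants. Given $X_0$ and $V_0\in\Omega$, the rates (2) define the walk up to a possible explosion time. We put $b=\mathbf 1_{\{0\}}$, so that $V_t=V_0+b*\mathcal O_t$ in both models.

On the torus $(\mathbb Z/N\mathbb Z)^d$, consider the law on profiles modulo constants with density proportional to $\exp(-\sum_{x,i}\Phi(\nabla_iV(x)))$. The laws of the gradients are tight as $N\to\infty$ (Appendix B.1). The *stationary measure* $\mu$ is any subsequential limit. When $\Phi$ is quadratic, $\mu$ is the law of a discrete Gaussian free field modulo constants.

### 2.2 Self-Repelling Brownian Polymer

Let $b$ be a real, even Schwartz function with $\hat b\ge0$. Let $\Omega$ be the space of smooth functions on $\mathbb R^d$ whose gradient grows at most linearly, again modulo constants. For $V_0\in\Omega$, the drift in (3) is locally Lipschitz in the path and has linear growth. Hence (3) has a unique global strong solution.

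The *stationary measure* $\mu$ is the law on $\Omega$ under which $\nabla V$ is centered Gaussian with

$$\mathbb E_\mu[\nabla_iV(x)\nabla_lV(y)]=\frac1{(2\pi)^d}\int e^{ip\cdot(x-y)}\,\frac{p_ip_l}{|p|^2}\,\hat b(p)\,dp.\tag{9}$$

This is the mollified free field of [8, 20, 23].

### 2.3 Dynamics and Stationary Profile

For fixed $V_0$, the occupied process $(\mathcal O,X)$ is Markov. We record it through $Z_t=(X_t,V_t)$, a Markov process on $\mathbb X\times\Omega$. On functions of position alone, its generator is

$$\mathcal L\varphi(x,V)=\sum_{y\sim x}w(V(x)-V(y))(\varphi(y)-\varphi(x))\qquad\text{or}\qquad\mathcal L\varphi=\tfrac12\Delta\varphi-\nabla V\cdot\nabla\varphi.$$

Define the following functions of $(x,V)$, for $i=1,\dots,d$.

| | $a_i$ | $c_i$ | $j_i$ |
|---|---|---|---|
| Walk | $w(\nabla_iV(x))$ | $w(\nabla_iV(x))+w(-\nabla_iV(x))$ | $\Phi'(\nabla_iV(x))$ |
| Polymer | $1/2$ | $1$ | $\nabla_iV(x)$ |

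In both cases $a_i\le c_i$, and $c_i$ is bounded away from zero. Writing $(a\nabla\varphi)_i=a_i\nabla_i\varphi$, we have

$$\mathcal L\varphi=\operatorname{div}(a\nabla\varphi)-j\cdot\nabla\varphi.\tag{10}$$

For the walk, this follows from $w(u)-\Phi'(u)=w(-u)$.

Depositing a measure $\mathfrak o$ on the profile $V$ changes its energy by

$$Q(V,\mathfrak o)=\begin{cases}\displaystyle\sum_{x,i}\big[\Phi(\nabla_i(V+b*\mathfrak o)(x))-\Phi(\nabla_iV(x))\big]&\text{(walk)},\\[1ex] -\langle\Delta V,\mathfrak o\rangle-\tfrac12\langle\Delta b*\mathfrak o,\mathfrak o\rangle&\text{(polymer)}.\end{cases}\tag{11}$$

**Proposition 1.** *The measure $\mu$ has the following properties.*

I. (Symmetry) *It is invariant under translations and under $V\mapsto-V$.*

II. (Quasi-Invariance) *For every $\mathfrak o$ and every measurable $F\ge0$,*
$$\mathbb E_\mu\big[F(V+b*\mathfrak o)\,e^{-Q(V,\mathfrak o)}\big]=\mathbb E_\mu[F(V)].$$

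III. (Bounded Covariance) *We have $\mathbb E_\mu[c_i+j_i^2]<\infty$. For every deterministic vector $\xi$ of complex test functions,*
$$\mathbb E_\mu\Big|\int j\cdot\xi\,dx\Big|^2\le C\int|\xi|^2\,dx.\tag{12}$$
*For a walk with $\inf\Phi''>0$, the bound (12) also holds with $\nabla V$ in place of $j$.*

*Proof.* See Appendix B.1. ∎

### 2.4 Time Reversal

Let $\mathbb P_z$ be the law of $Z$ started from $z$. Let $\mathbb P$ be its law when $X_0=0$ and $V_0\sim\mu$. We also spread the starting point over all of space, and set

$$m=\lambda\otimes\mu,\qquad\mathbb P_m=\int\mathbb P_z\,m(dz).$$

The dynamics commute with translations. By Proposition 1 I, the $\sigma$-finite measure $\mathbb P_m$ therefore satisfies

$$\mathbb E_m[F(Z)]=\int\mathbb E\Big[F\big((x+X_t,\,V_t(\cdot-x))_{t\ge0}\big)\Big]\,dx,\qquad F\ge0.\tag{13}$$

Given $T>0$, define $Z^*_t=(X_{T-t},-V_{T-t})$ for $t\le T$, taking the right-continuous version for the walk.

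**Theorem 2.1.** (Time reversal) *There is no explosion under $\mathbb P_m$ or $\mathbb P$. Under $\mathbb P_m$, the paths $Z^*$ and $(Z_t)_{t\le T}$ have the same law. In particular, $m$ is invariant for $Z$.*

*Proof.* See Appendix A. ∎

## 3 Itô Calculus

### 3.1 Occupation Derivative and Martingales

Consider first the polymer. Call a measurable functional $U(x,V)$ *affine* if it is smooth in $x$ and if, for some smooth $h$ and all $x,V,\mathfrak o$,

$$U(x,V\pm b*\mathfrak o)=U(x,V)\pm\langle h(x,\cdot),\mathfrak o\rangle.$$

Its occupation derivative is its response to a Dirac mass deposited at the current position, namely $\partial_{\mathfrak o}U(x,V)=h(x,x)$. Itô's formula for occupied processes [21, Theorem 3.1] reads

$$dU(Z_t)=\Big(\partial_{\mathfrak o}U-\nabla V\cdot\nabla U+\tfrac12\Delta U\Big)(Z_t)\,dt+\nabla U(Z_t)\cdot dW_t.\tag{14}$$

For affine $U$, this is also a case of the Itô–Wentzell formula. Indeed, $U(x,V_t)=U(x,V_0)+\int_0^th(x,X_s)\,ds$ is adapted, smooth in $x$ and $\mathcal C^1$ in $t$.

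**Definition 1.** A measurable vector field $J:\mathbb X\times\Omega\to\mathbb R^d$ is *admissible* if its energy

$$\mathcal E(J)=\mathbb E_\mu\int\sum_{i=1}^d\frac{J_i^2}{c_i}\,dx$$

is finite and if, in the case of the polymer, $J=\nabla U$ for an affine functional $U$.

We attach a martingale $M^J$ to each admissible field. For the polymer, $M^J_t=\int_0^tJ(Z_s)\cdot dW_s$ is the martingale in (14). For the walk, put

$$\theta(x,x+e_i,V)=-\theta(x+e_i,x,V)=\frac{J_i(x,V)}{c_i(x,V)},$$

and let $N_t$ be the sum of $\theta(X_{s-},X_s,V_s)$ over the jump times $s\le t$. Then set

$$M^J_t=N_t-\int_0^t\sum_{y\sim X_s}w\big(V_s(X_s)-V_s(y)\big)\,\theta(X_s,y,V_s)\,ds.\tag{15}$$

By invariance of $m$, we have $\mathbb E_m\langle M^J\rangle_T=T\mathcal E(J)$. For the walk, the two orientations of an edge contribute $c_i\theta^2=J_i^2/c_i$ to this identity. Applying Doob's inequality under each $\mathbb P_z$ and integrating in $z$ yields

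$$\mathbb E_m\big[|M^J_T|^2\big]=T\mathcal E(J),\qquad\mathbb E_m\Big[\sup_{t\le T}|M^J_t|^2\Big]\le4T\mathcal E(J).\tag{16}$$

**Example 2.** For a test function $\varphi$, the field $c\nabla\varphi$ is admissible, and

$$M_t^{c\nabla\varphi}=\varphi(X_t)-\varphi(X_0)-\int_0^t\mathcal L\varphi(Z_s)\,ds,\qquad\mathcal E(c\nabla\varphi)\le C\int|\nabla\varphi|^2dx.\tag{17}$$

### 3.2 Running the Flow Backward

Along $Z^*$, the terms $\partial_{\mathfrak o}U$ and $\nabla V\cdot\nabla U$ in (14) change sign, while $\Delta U$ does not. Adding the forward and backward formulae leaves only the Laplacian. This gives the following estimate, which involves no derivative with respect to the profile.

**Theorem 3.1.** *For every admissible field $J$ and every $T>0$,*

$$\mathbb E_m\bigg[\sup_{t\le T}\Big|\int_0^t\operatorname{div}J(Z_s)\,ds\Big|^2\bigg]\le25\,T\,\mathcal E(J),\tag{18}$$

*where the divergence is taken in $x$ with $V$ frozen.*

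*Proof.* See Appendix B.2. ∎

#### 3.2.1 Connection with the Dirichlet Principle

For nonreversible chains on a countable space, Gaudillière and Landim [6] express capacities as infima over test functions and flows. They deduce the recurrence of planar cycle random walks in a static environment, under a second moment condition on the winding numbers. In our setting, the environment is infinite-dimensional and is modified by the particle, and the drift is not divergence-free. Theorem 3.1 replaces their variational formula. It lets us solve a separate equation in $x$ for each frozen profile.

An iterated logarithm also appears in Sethuraman's lower bound [17] on the Green function of a second class particle in planar asymmetric exclusion. Bounds of that kind concern the *expected* number of returns. As $X$ alone is not Markov, an infinite expectation would not imply (4). We estimate hitting probabilities instead.

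## 4 Recurrence in the Plane

Throughout this section, $d\le2$ and $r>0$. Set $\rho(x)=\log(2+|x|)$ if $d=2$, and $\rho(x)=1+|x|$ if $d=1$.

### 4.1 Sending the Drift to the Origin

The term $j\cdot\nabla\varphi$ in (10) has a nonzero integral in general. In dimension $d\le2$, it is then not the divergence of a square-integrable field. However, we only need the drift until the particle hits $B_r$, so the excess mass can be placed in that ball.

**Proposition 2.** *For every real test function $\varphi$, there is an admissible field $J$ such that*

$$\operatorname{div}J=\mathcal L\varphi\ \text{ on }(\mathbb X\setminus B_r)\times\Omega,\qquad\mathcal E(J)\le C\int|\nabla\varphi|^2\rho\,dx.$$

*Proof.* See Appendix B.3. ∎

### 4.2 Sublinear Range

Let $S_T^r=\bigcup_{t\le T}(X_t+B_r)$ be the sausage around the path. For the walk and $r<1$, this is the set of visited sites. By (13),

$$\mathbb E\,\lambda(S^r_T)=\mathbb P_m(\tau_r\le T),\qquad\tau_r=\inf\{t\ge0:X_t\in B_r\}.\tag{19}$$

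**Theorem 4.1.** (Range) *If $d\le2$, then for all $T\ge3$,*

$$\mathbb E\,\lambda(S_T^r)\le\frac{CT}{\log\log T}.$$

*Proof.* The left side increases with $T$, so we may assume that $T$ is large. Let $R=T^{1/4}$ and $\ell(u)=\log\log(e+u)$. Fix a smooth function $\chi$ equal to one on $[0,\frac12]$ and to zero on $[1,\infty)$, and put

$$\varphi(x)=\chi\big(\ell(|x|)/\ell(R)\big).$$

For large $T$, this test function equals one on $B_r$. It vanishes outside $B_R$, and

$$|\nabla\varphi(x)|\le\frac{C\,\mathbf 1_{\{|x|\le R+1\}}}{\ell(R)\,(e+|x|)\log(e+|x|)}.$$

In both dimensions, it follows that

$$\int|\nabla\varphi|^2\rho\,dx\le\frac C{\ell(R)^2}\int_0^{R+1}\frac{du}{(e+u)\log(e+u)}\le\frac C{\ell(R)}.\tag{20}$$

Let $J$ be the field given by Proposition 2. On the event $\{X_0\notin B_R,\ \tau_r\le T\}$, formula (17) gives

$$1=\varphi(X_{\tau_r})-\varphi(X_0)=M^{c\nabla\varphi}_{\tau_r}+\int_0^{\tau_r}\operatorname{div}J(Z_s)\,ds.$$

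We square this identity and apply (16), (18) and (20). Since $\rho$ is bounded below, we obtain

$$\mathbb P_m(X_0\notin B_R,\ \tau_r\le T)\le8T\,\mathcal E(c\nabla\varphi)+50T\,\mathcal E(J)\le\frac{CT}{\ell(R)}.$$

Finally, $\mathbb P_m(X_0\in B_R)=\lambda(B_R)\le C\sqrt T$. The claim follows from (19). ∎

### 4.3 Infinitely Many Returns

We now use a quantitative form of (1). Call a measurable set $G\subseteq\mathbb X\times\Omega$ *homogeneous* if it is invariant under the maps $(x,V)\mapsto(x+y,V(\cdot-y))$. For such a set, write

$$\mathcal O^G_T(A)=\int_0^T\mathbf 1_{\{X_t\in A,\ Z_t\in G\}}\,dt.$$

**Proposition 3.** *For every homogeneous $G$ and all $K,T>0$,*

$$\mathbb P\big(Z_0\in G,\ \mathcal O_T^G(B_{2r})\le K\big)\le\frac{K\,\mathbb E\,\lambda(S_T^r)}{T\,\lambda(B_r)}.\tag{21}$$

*Proof.* Let $I=\{t\le T:X_t\in B_r,\ Z_t\in G\}$. Call a time $t\in I$ *late* if

$$\int_t^{t+T}\mathbf 1_{\{X_s-X_t\in B_{2r},\ Z_s\in G\}}\,ds\le K.$$

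If $t$ is late, then $I\cap[t,T]$ has length at most $K$. Letting $t$ approach the infimum of the late times shows that their total length is at most $K\mathbf 1_{\{\tau_r\le T\}}$.

By the Markov property, the invariance of $m$ and (13), the $\mathbb P_m$-integral of this length equals $T\lambda(B_r)$ times the left side of (21). Now use (19). ∎

**Theorem 4.2.** (Recurrence) *Let $d\le2$. For $\mu$-almost every initial profile, the walk and the polymer started at the origin almost surely satisfy $\mathcal O_\infty(A)=\infty$ for every nonempty open $A\subseteq\mathbb X$. Moreover, for all $K>0$ and $T\ge3$,*

$$\mathbb P\big(\mathcal O_T(B_r)\le K\big)\le\frac{CK}{\log\log T}.\tag{22}$$

*Proof.* *Step 1* (Returns to visited places). Theorem 4.1 and Proposition 3, applied with radius $r/2$ and $G=\mathbb X\times\Omega$, give (22). For general homogeneous $G$, let $T\to\infty$ and then $K\to\infty$ in (21). For every $\varepsilon>0$, we find that

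$$\mathcal O_\infty^G(B_\varepsilon)=\infty\qquad\mathbb P\text{-a.s. on }\{Z_0\in G\}.\tag{23}$$

In particular, the event $\{\mathcal O_\infty(X_t+B_\varepsilon)<\infty\}$ is $\mathbb P_m$-null for $t=0$. By invariance of $m$, it is $\mathbb P_m$-null for each $t$. Using (13), we get

$$\mathcal O_\infty(X_t+B_\varepsilon)=\infty\quad\text{for all rational }t\ge0,\qquad\mathbb P\text{-a.s.}\tag{24}$$

*Step 2* (Every ball is visited). Fix $y\in\mathbb X$, and let $\tau$ be the hitting time of $y+B_{2\varepsilon}$. The sets

$$G_n=\big\{z=(x,V):\ \mathbb P_z(X\text{ hits }x+y+B_\varepsilon\text{ by time }n)\ge1/n\big\},\qquad n\ge1,$$

are homogeneous. They cover $\mathbb X\times\Omega$, because the rates of the walk are positive and the law of the polymer is locally equivalent to Wiener measure. The Markov property gives

$$\mathbb E\int_0^\tau\mathbf 1_{\{X_t\in B_\varepsilon,\ Z_t\in G_n\}}\,dt\le n\int_0^\infty\mathbb P(t<\tau\le t+n)\,dt\le n^2.$$

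Comparing with (23), we see that $\tau<\infty$ almost surely on $\{Z_0\in G_n\}$. As $n$ is arbitrary, $\tau<\infty$ almost surely.

By right-continuity, $X_t\in y+B_{3\varepsilon}$ at some rational time $t$. Then (24) gives $\mathcal O_\infty(y+B_{4\varepsilon})=\infty$. Letting $y$ and $\varepsilon$ range over countable dense sets proves (4) under $\mathbb P$. Fubini's theorem gives the statement for $\mu$-almost every profile. ∎

## 5 Local Times and Pólya's Dichotomy

### 5.1 Fewer Returns than Simple Random Walk

Each return raises the profile at the origin relative to distant points. In the plane, this height difference has stationary fluctuations of order at most $\sqrt{\log T}$, which limits the local time. We say that the repulsion is *strict* if $\inf\Phi''>0$ for the walk, or $\hat b(0)>0$ for the polymer. Exponential rates and Gaussian kernels are examples.

**Theorem 5.1.** *Let $d=2$ and suppose that the repulsion is strict. Then for all $r,K>0$ and $T\ge3$,*

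$$\mathbb P\big(\mathcal O_T(B_r)>K\big)\le\frac{C\log T}{K^2},\qquad\mathbb E\,\lambda(S_T^r)\ge\frac T{C\sqrt{\log T}}.\tag{25}$$

*Proof.* See Appendix B.4. ∎

**Remark 1.** The variance predicted in [23] suggests that $\mathbb P(X_t\in B_r)$ has order $1/(t\sqrt{\log t})$. We therefore expect the orders $\sqrt{\log T}$ and $T/\sqrt{\log T}$ in Theorem 5.1 to be the true ones. We do not prove this.

### 5.2 Higher Dimensions

For $d\ge3$, mass can be sent to infinity at finite cost. Transience then follows from the usual comparison with the symmetric part of the generator.

**Theorem 5.2.** (Transience) *If $d\ge3$, then $\mathbb E\,\mathcal O_\infty(B_r)<\infty$ for every $r>0$.*

*Proof.* Take a test function $f\ge\mathbf 1_{B_{2r}}$. By (7), the deterministic field $J=\nabla\Delta^{-1}f$ is admissible. Theorem 3.1, the invariance of $m$ and (13) give

$$\begin{aligned}25\,T\mathcal E(J)\ge\mathbb E_m\big[\mathcal O_T(B_{2r})^2\big]&=2\int_0^T(T-t)\,\mathbb P_m(X_0,X_t\in B_{2r})\,dt\\&\ge2\lambda(B_r)\int_0^T(T-t)\,\mathbb P(X_t\in B_r)\,dt.\end{aligned}$$

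Divide by $T$ and let $T\to\infty$. ∎

## A Chronology Invariance and Time Reversal

The likelihood of a path depends on the order in which it visits space. Its ratio to the likelihood of the reversed path does not: it is an occupation functional, hence chronology-invariant in the sense of [21, Appendix A]. We show that this ratio is $e^{-Q}$, which is exactly the factor in Proposition 1 II.

*Proof of Theorem 2.1.* Identify a path $(Z_t)_{t\le T}$ with the pair $(X,V_0)$, and write $X^*_t=X_{T-t}$. The occupation flow of $X^*$ is $\mathcal O_T-\mathcal O_{T-t}$, so $Z^*$ is identified with $(X^*,-V_T)$.

*Step 1* (Energy). Differentiate (11) with respect to $\mathfrak o$ in the direction $\delta_x$. In both models, the result is $-\operatorname{div}j(x,V+b*\mathfrak o)$. Since $d\mathcal O_t=\delta_{X_t}dt$, the chain rule gives

$$Q(V_0,\mathcal O_T)=-\int_0^T\operatorname{div}j(Z_t)\,dt.\tag{26}$$

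*Step 2* (Likelihoods). We use a reference measure $\mathbb W$ on paths that is invariant under $X\mapsto X^*$.

For the walk, let $\mathbb W$ be counting measure on finite nearest-neighbor sequences, times Lebesgue measure on the ordered jump times. Given $V_0$, paths that do not explode by time $T$ have density

$$D(X,V_0)=\prod_{\text{jumps }t}w\big(V_t(X_{t-})-V_t(X_t)\big)\ \exp\Big(-\int_0^T\sum_{y\sim X_t}w\big(V_t(X_t)-V_t(y)\big)\,dt\Big).$$

Passing to $(X^*,-V_T)$ exchanges the endpoints of each jump and changes the sign of the profile. The product is therefore unchanged, while each $w(u)$ in the exponent becomes $w(-u)$.

For the polymer, let $\mathbb W$ be Wiener measure with initial distribution $\lambda$. The drift has linear growth, so Girsanov's theorem [9, Corollary 3.5.16] gives the density

$$D(X,V_0)=\exp\Big(-\int_0^T\nabla V_t(X_t)\cdot dX_t-\frac12\int_0^T|\nabla V_t(X_t)|^2dt\Big).$$

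Fix a representative of $V_0$. The functional $(\mathfrak o,x)\mapsto(V_0+b*\mathfrak o)(x)$ has occupation derivative $b(0)$. Itô's formula then removes the stochastic integral:

$$\log D(X,V_0)=V_0(X_0)-V_T(X_T)+b(0)T+\frac12\int_0^T\big(\Delta V_t-|\nabla V_t|^2\big)(X_t)\,dt.$$

We take this pathwise expression as our version of $D$. On passing to $(X^*,-V_T)$, the Laplacian term changes sign and the sum of the other terms is unchanged.

In both models, (26) now yields

$$D(X,V_0)=D(X^*,-V_T)\,e^{-Q(V_0,\mathcal O_T)}.\tag{27}$$

*Step 3* (Change of variables). Fix $X$ and a measurable $F\ge0$. By (27) and Proposition 1 I–II,

$$\begin{aligned}\int F(X^*,-V-b*\mathcal O_T)\,D(X,V)\,\mu(dV)&=\int(FD)(X^*,-V-b*\mathcal O_T)\,e^{-Q(V,\mathcal O_T)}\,\mu(dV)\\&=\int(FD)(X^*,V)\,\mu(dV).\end{aligned}$$

Integrate over $X$ with respect to $\mathbb W$. If $\zeta$ denotes the explosion time, we obtain

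$$\mathbb E_m[F(Z^*);\,T<\zeta]=\mathbb E_m[F(Z);\,T<\zeta].\tag{28}$$

*Step 4* (No explosion). Only the walk remains to be considered. By (28) and the symmetry of $\mu$, we have $\mathbb E_m[f(Z_t);t<\zeta]\le\int f\,dm$ for all $f\ge0$ and $t>0$. Choose

$$f(x,V)=\mathbf 1_{\{x=0\}}\sum_{y\sim x}w(V(x)-V(y)).$$

By (13) and Proposition 1 III,

$$\mathbb E\Big[\sum_{y\sim X_t}w\big(V_t(X_t)-V_t(y)\big);\ t<\zeta\Big]\le C.$$

The expected number of jumps before $T\wedge\zeta$ is thus at most $CT$. Hence $\zeta=\infty$ almost everywhere, under $\mathbb P$ and under $\mathbb P_m$. The equality in law now follows from (28). Evaluating it at time $0$ and using the symmetry of $\mu$ shows that $m$ is invariant. ∎

## B Proofs

### B.1 Proposition 1

*Polymer.* Property I and the moment bound are clear. By (9),

$$\mathbb E_\mu\Big|\int\nabla V\cdot\xi\,dx\Big|^2=\frac1{(2\pi)^d}\int\frac{|p\cdot\hat\xi(p)|^2}{|p|^2}\,\hat b(p)\,dp\le\|\hat b\|_\infty\int|\xi|^2dx,$$

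which proves III.

For II, consider the centered Gaussian variable $\Gamma=-\langle\Delta V,\mathfrak o\rangle$. Formula (9) gives

$$\operatorname{Cov}(\nabla V(x),\Gamma)=\nabla(b*\mathfrak o)(x),\qquad\operatorname{Var}\Gamma=-\langle\Delta b*\mathfrak o,\mathfrak o\rangle.$$

Thus $Q=\Gamma+\frac12\operatorname{Var}\Gamma$. By the Cameron–Martin theorem, $V+b*\mathfrak o$ has law $\mu$ under $e^{-Q}\mu$.

*Walk.* Let $\mu_N$ be the torus measure, with $N\ge3$ and $V$ pinned to zero at one site. Write $\nabla_eV$ for the gradient along a positively oriented edge $e$. The function $\Phi$ is even, nondecreasing in $|u|$, and grows at least linearly. In particular, $\mu_N$ is well defined.

*Step 1* (Moments). The law of $\nabla_eV$ has density proportional to $e^{-\Phi(u)}q(u)$, where $q$ is obtained by integrating the weights of the other edges. The function $q$ is even. It is also log-concave, since marginals of log-concave functions are log-concave [15]. Hence $q$ is nonincreasing in $|u|$. Chebyshev's inequality for oppositely monotone functions gives

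$$\mathbb E_{\mu_N}\big[e^{2\kappa\Phi(\nabla_eV)}\big]\le\frac{\int_{\mathbb R}e^{-(1-2\kappa)\Phi(u)}du}{\int_{\mathbb R}e^{-\Phi(u)}du}<\infty.\tag{29}$$

This proves tightness. By (8), it also bounds the expectations of $c_i$, $j_i^2$ and $\Phi''(\nabla_eV)$, uniformly in $N$.

*Step 2* (Covariance). We use the Brascamp–Lieb inequality [2, Theorem 4.1]. Let $H\in\mathcal C^2(\mathbb R^n)$ have positive definite Hessian $H''$, and let $e^{-H}$ be integrable. Under the probability measure proportional to $e^{-H}$, every square-integrable $F\in\mathcal C^1$ satisfies

$$\operatorname{Var}F\le\mathbb E\Big[\sup_{v\ne0}\frac{(F'[v])^2}{H''[v,v]}\Big].$$

For real $\xi$ and $\varepsilon>0$, take

$$H=\sum_e\big(\Phi(\nabla_eV)+\varepsilon(\nabla_eV)^2\big),\qquad F=\sum_e\xi_e\Phi'(\nabla_eV).$$

Then $F$ is odd, and it is square-integrable by (29). The Cauchy–Schwarz inequality gives

$$(F'[v])^2=\Big(\sum_e\xi_e\Phi''(\nabla_eV)\nabla_ev\Big)^2\le H''[v,v]\sum_e\xi_e^2\,\Phi''(\nabla_eV).$$

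Letting $\varepsilon\downarrow0$ by dominated convergence and using Step 1, we get $\mathbb E_{\mu_N}[F^2]\le C\sum_e\xi_e^2$.

If $\inf\Phi''>0$, the same argument applies to $F=\sum_e\xi_e\nabla_eV$, because

$$(F'[v])^2\le(\inf\Phi'')^{-1}H''[v,v]\sum_e\xi_e^2.$$

Complex $\xi$ are handled by separating real and imaginary parts.

*Step 3* (Limit). Property I passes from $\mu_N$ to $\mu$. So do the bounds in III, since they concern nonnegative continuous functions of finitely many gradients.

For large $N$, property II holds under $\mu_N$ by translation invariance of Lebesgue measure. Let $F$ be a continuous, compactly supported function of the gradients on a finite set of edges that contains all edges touching the support of $\mathfrak o$. Both integrands in II are then bounded and continuous, so the identity passes to the limit. Such functions determine the finite-dimensional marginals of the measures on the two sides, which proves II for all $F\ge0$. ∎

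### B.2 Theorem 3.1

Set $J^*(x,V)=J(x,-V)$. This field is admissible. It has the same energy as $J$, because $\mu$ and $c_i$ are invariant under $V\mapsto-V$.

By (14) and (15), the martingales of Section 3.1 are functionals of the path. Let $M=M^J$, and let $M^*$ be $M^{J^*}$ evaluated along $Z^*$. We claim that, for every $t\le T$ that is not a jump time,

$$M_t+M^*_T-M^*_{T-t}=-\int_0^t\operatorname{div}J(Z_s)\,ds.\tag{30}$$

For the polymer, write $J=\nabla U$. The functional $U(x,-V)$ is affine with kernel $-h$. Hence (14) gives

$$\begin{aligned}M_t&=U(Z_t)-U(Z_0)-\int_0^t\Big(\partial_{\mathfrak o}U-\nabla V\cdot\nabla U+\tfrac12\Delta U\Big)(Z_s)\,ds,\\M^*_T-M^*_{T-t}&=U(Z_0)-U(Z_t)-\int_0^t\Big(-\partial_{\mathfrak o}U+\nabla V\cdot\nabla U+\tfrac12\Delta U\Big)(Z_s)\,ds.\end{aligned}$$

Adding the two lines proves (30).

For the walk, reversal changes the direction of each jump, and $\theta$ is antisymmetric. Therefore

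$$M^*_T-M^*_{T-t}=-N_t-\int_0^t\sum_{y\sim X_s}w\big(V_s(y)-V_s(X_s)\big)\,\theta(X_s,y,V_s)\,ds.$$

Adding (15) proves (30), since the definition of $\theta$ gives

$$\sum_{y\sim x}\big[w(V(x)-V(y))+w(V(y)-V(x))\big]\,\theta(x,y,V)=\operatorname{div}J(x,V).$$

The right side of (30) is continuous in $t$. Its absolute value is thus bounded, for all $t\le T$, by

$$\sup_{s\le T}|M_s|+|M_T^*|+\sup_{s\le T}|M^*_s|.$$

By Theorem 2.1, the bounds (16) hold for $M^*$ as well as for $M$. The norm of this sum in $L^2(\mathbb P_m)$ is therefore at most $(2+1+2)\sqrt{T\mathcal E(J)}$. ∎

### B.3 Proposition 2

Fix a nonnegative test function $k$ supported in $B_r$, with $\int k\,dx=1$. For each profile $V$, define

$$g=j\cdot\nabla\varphi,\qquad f=g-\Big(\int g\,dx\Big)k,\qquad J=a\nabla\varphi-\nabla\Delta^{-1}f.$$

Then $f$ is a test function with zero integral. By (10),

$$\operatorname{div}J=\mathcal L\varphi+\Big(\int g\,dx\Big)k,$$

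which equals $\mathcal L\varphi$ outside $B_r$.

For the polymer, $J=\nabla U$ with $U=\frac12\varphi-\Delta^{-1}f$. As $f$ is linear in $V$, the functional $U$ is affine. Its kernel is the smooth function $h(x,y)=-\Delta^{-1}[f(\cdot,b(\cdot-y))](x)$.

It remains to bound the energy. Since $a_i^2/c_i\le c_i$ and $c_i$ is bounded below, (7) and Proposition 1 III give

$$\mathcal E(J)\le C\int|\nabla\varphi|^2dx+C\int\frac{\mathbb E_\mu|\hat f(p)|^2}{|p|^2}\,dp.\tag{31}$$

*Step 1* (High frequencies). By Plancherel's identity, the region $|p|>1$ contributes at most

$$C\,\mathbb E_\mu\int f^2dx\le C\,\mathbb E_\mu\int g^2dx+C\,\mathbb E_\mu\Big(\int g\,dx\Big)^2\le C\int|\nabla\varphi|^2dx.$$

The last inequality uses $\mathbb E_\mu|j|^2<\infty$ and (12).

*Step 2* (Low frequencies). We have

$$\hat f(p)=\int j(x,V)\cdot\nabla\varphi(x)\,\big(e^{-ip\cdot x}-\hat k(p)\big)\,dx.$$

Since $k$ is a probability density on $B_r$,

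$$|e^{-ip\cdot x}-\hat k(p)|\le\min\{2,\ |p|(|x|+r)\}.$$

Apply (12) for each $p$, with $\xi(x)=\nabla\varphi(x)(e^{-ip\cdot x}-\hat k(p))$. This yields

$$\int_{|p|\le1}\frac{\mathbb E_\mu|\hat f(p)|^2}{|p|^2}\,dp\le C\int|\nabla\varphi(x)|^2\int_{|p|\le1}\min\Big\{\frac4{|p|^2},\ (|x|+r)^2\Big\}\,dp\,dx.$$

Split the inner integral at $|p|=1/(2+|x|)$. It is at most $C\log(2+|x|)$ if $d=2$, and at most $C(1+|x|)$ if $d=1$. In either case it is at most $C\rho(x)$.

As $\rho$ is bounded below, inserting both steps into (31) completes the proof. ∎

### B.4 Theorem 5.1

*Step 1* (Height of the origin). We construct a linear functional $Y$ of the profile and two functions $q,\nu$ on $\mathbb X$ such that

$$Y(b*\mathfrak o)=\langle q-\nu,\mathfrak o\rangle,\qquad q\ge\mathbf 1_{B_{2r}},\qquad0\le\nu\le\frac CT,\qquad\mathbb E_\mu[Y^2]\le C\log T.\tag{32}$$

For the walk, we use the flow generated by Pólya's urn, as in [11]. Run a random path from the origin for $n=\lceil T\rceil$ steps. From $x$, it moves to $x+e_i$ with probability $(x_i+1)/(x_1+x_2+2)$, for $i=1,2$. By induction, its position after $l$ steps is uniform on the $l+1$ points of the first quadrant with $x_1+x_2=l$.

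Let $\nu_0\le1/T$ be the law of the endpoint, and let $\xi_e$ be the probability that the path uses the edge $e$. Then

$$Y_0(V):=V(0)-\sum_x\nu_0(x)V(x)=-\sum_e\xi_e\nabla_eV.$$

Among the edges leaving level $l$, the numbers $\xi_e$ are at most $1/(l+1)$ and sum to one. Hence $\sum_e\xi_e^2\le C\log T$, and Proposition 1 III gives $\mathbb E_\mu[Y_0^2]\le C\log T$. Summing the translates of $Y_0$ over $B_{2r}$ yields (32), with $q=\mathbf 1_{B_{2r}}$.

For the polymer, choose $\delta\in(0,1/(2r)]$ such that $\hat b\ge\hat b(0)/2$ on $\{|p|\le2\delta\}$. Let $\eta$ be a smooth even probability density supported in $\{|p|\le\delta\}$, and put

$$q(x)=4\Big(\int\cos(p\cdot x)\,\eta(p)\,dp\Big)^2,\qquad\nu(x)=\frac1T\,q\Big(\frac x{\sqrt T}\Big).$$

Since $\cos1>\frac12$, we have $q\ge\mathbf 1_{B_{2r}}$. Both $\hat q(p)$ and $\hat\nu(p)=\hat q(\sqrt Tp)$ are smooth and supported in $\{|p|\le2\delta\}$. Thus $\hat f=(\hat q-\hat\nu)/\hat b$, extended by zero, defines a real Schwartz function with zero integral and $b*f=q-\nu$.

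Set $Y(V)=\int fV\,dx$. By (9),

$$\mathbb E_\mu[Y^2]=\frac1{(2\pi)^2}\int_{|p|\le2\delta}\frac{|\hat q(p)-\hat q(\sqrt Tp)|^2}{\hat b(p)\,|p|^2}\,dp\le C\int_{|p|\le2\delta}\min\Big\{\frac1{|p|^2},\,T\Big\}\,dp\le C\log T.$$

This proves (32).

*Step 2* (Local time). Let $I=\{t\le2T:X_t\in B_{2r}\}$, and write $|\cdot|$ for the length of a set of times. By (32), there is a constant $C_0$ such that

$$Y(V_{t'})-Y(V_t)\ge|I\cap[t,t']|-C_0,\qquad0\le t\le t'\le2T.\tag{33}$$

We may assume that $K\ge2C_0$, since otherwise the first bound in (25) holds after enlarging $C$.

Let $I_K$ be the set of times $t\le T$ such that $X_t\in B_r$ and $(\mathcal O_{t+T}-\mathcal O_t)(X_t+B_r)>K$. For $t\in I_K$, there is a first time $t'\le2T$ with $|I\cap[t,t']|=K$. By (33), at least one of $|Y(V_t)|$ and $|Y(V_{t'})|$ is at least $K/4$.

The clock $t\mapsto|I\cap[0,t]|$ identifies $I$ with $[0,|I|]$, up to null sets, and preserves length. In this clock, the map $t\mapsto t'$ is the translation by $K$. Therefore

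$$|I_K|\le2\,\big|\{t\in I:|Y(V_t)|\ge K/4\}\big|.$$

Integrate with respect to $\mathbb P_m$, and use (13) and the invariance of $m$. We obtain

$$T\lambda(B_r)\,\mathbb P\big(\mathcal O_T(B_r)>K\big)\le4T\lambda(B_{2r})\,\mu\big(|Y|\ge K/4\big)\le\frac{CT\log T}{K^2},$$

which is the first bound in (25).

*Step 3* (Range). Apply that bound with radius $2r$. If $K$ is a sufficiently large multiple of $\sqrt{\log T}$, then $\mathbb P(\mathcal O_T(B_{2r})\le K)\ge\frac12$. Proposition 3 with $G=\mathbb X\times\Omega$ now gives the second bound in (25). ∎
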